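\documentclass[11pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\KI}{\mathbb{K}\tilde{\times}I}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hvol}{hvol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\intt}{int}
\DeclareMathOperator{\II}{II}

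\title[Complete 3-manifolds of positive scalar curvature]{Complete 3-manifolds of positive scalar curvature with arbitrary decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Scalar curvature, open $3$-manifolds, infinite connected sums, quadratic decay.}

\begin{document}

\begin{abstract}
An orientable 3-manifold is shown to carry a complete metric of positive scalar curvature if and only if it is a possibly infinite connected sum of spherical manifolds and copies of $\Sp^2\times\Sp^1$ and $\R^2\times\Sp^1$. Nothing is assumed on the decay of the curvature, on the geometry at infinity or on the fundamental group. This removes the decay hypothesis from the decomposition theorems of Balacheff--Gil Moreno de Mora Sard\`a--Sabourau and of Chen, and answers Yau's classification problem for orientable 3-manifolds. Each of these connected sums has a complete metric of positive scalar curvature with at most $\frac23$-quadratic decay, which settles the remaining half of Gromov's Critical Rate of Decay Conjecture in dimension three. We also obtain a decomposition when the scalar curvature is only positive outside a compact set.
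\end{abstract}

\maketitle

\section{Introduction}

Which 3-manifolds carry a complete Riemannian metric whose scalar curvature $\scal$ is positive? The question appears in Yau's list of problems \cite[Problem 27]{Yau82}. For closed orientable manifolds, the answer comes from the work of Schoen--Yau \cite{SY79}, Gromov--Lawson \cite{GL80a,GL80b,GL83} and Perelman \cite{Per03}: they are the connected sums of copies of $\Sp^2\times\Sp^1$ and of \emph{spherical manifolds}, that is, quotients of the round 3-sphere by free isometric actions.

An open 3-manifold need not have any prime decomposition \cite{Sco77,Mai08}, so in the non-compact case the decomposition itself has to be extracted from the curvature. When $\scal$ is bounded below by a positive constant, this was done by Gromov \cite{Gro23} and Wang \cite{Wan23}, after partial results in \cite{CWY10,BBM11}. Later work allows the curvature to tend to zero at a controlled rate.

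\begin{definition}
Let $M$ be a complete Riemannian manifold with a basepoint $x$, and let $C>0$. We say that $\scal$ has \emph{at most $C$-quadratic decay at infinity} if $\scal(y)>C/d(x,y)^2$ for all $y$ outside some compact set.
\end{definition}

\begin{theorem}[\cite{BGS24,Che25}]\label{th:previous}
A complete orientable Riemannian 3-manifold whose scalar curvature is positive, with at most $C$-quadratic decay at infinity for some $C>\frac23$, is a possibly infinite connected sum of spherical manifolds and copies of $\Sp^2\times\Sp^1$.
\end{theorem}

Balacheff, Gil Moreno de Mora Sard\`a and Sabourau \cite{BGS24} proved this for $C>64\pi^2$ by means of the fill radius. Chen \cite{Che25} reached $C>\frac23$ with $\mu$-bubbles, and showed that $\R^2\times\Sp^1$ is a counterexample for every smaller constant.

Without a decay hypothesis, attention has centred on two test cases. Wang \cite{Wan24} excluded the Whitehead manifold and many other contractible manifolds. You and Zhang \cite{YoZ26} recently proved that, under nonnegative scalar curvature, a complete contractible 3-manifold is $\R^3$ and an open handlebody has genus at most one. This had been obtained under additional geometric hypotheses by Chodosh--Lai--Xu \cite{CLX25}, Yan--Zhu \cite{YaZ26} and, for handlebodies, Lott \cite{Lot26}.

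Here we treat all orientable 3-manifolds. Since a non-compact summand will occur, we use the following form of the notion of infinite connected sum; compare \cite{Sco77,BGS24}.

\begin{definition}\label{de:sum}
A \emph{sphere system} in a 3-manifold $M$ is a locally finite family $\cS$ of disjoint embedded 2-spheres. \emph{Surgery} along $\cS$ cuts $M$ along these spheres and attaches a 3-ball, called a \emph{cap}, to each new boundary component. The result is denoted by $M_\cS$. We say that $M$ is a \emph{possibly infinite connected sum} of the components of $M_\cS$.
\end{definition}

The spheres need not separate, and a non-compact summand may contain infinitely many caps. Our main result says that dropping the decay hypothesis from Theorem \ref{th:previous} creates exactly one new summand.

\begin{theorem}\label{th:main}
A connected orientable 3-manifold admits a complete Riemannian metric of positive scalar curvature if and only if it is a possibly infinite connected sum of spherical manifolds and copies of $\Sp^2\times\Sp^1$ and $\R^2\times\Sp^1$.
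\end{theorem}

By Kazdan's theorem \cite{Kaz82}, a complete manifold with $\scal\geq0$ which is not Ricci-flat has a complete metric with $\scal>0$. Since Ricci-flat 3-manifolds are flat, we get the following extension of the results of \cite{YoZ26}.

\begin{corollary}
A complete connected orientable Riemannian 3-manifold of nonnegative scalar curvature is flat or decomposes as in Theorem \ref{th:main}.
\end{corollary}

The classification also determines which decay rates can be achieved, a question raised by Gromov.

\begin{conjecture}[{Critical Rate of Decay Conjecture \cite[Section 3.6.1]{Gro23}}]\label{conj}
There is a constant $C_n>0$ such that, for every orientable $n$-manifold $M$ having a complete metric of positive scalar curvature:
\begin{enumerate}
\item for each $C<C_n$, some such metric on $M$ has at most $C$-quadratic decay at infinity;
\item if some such metric has at most $C$-quadratic decay at infinity with $C>C_n$, then $M$ has a complete metric with $\scal\geq1$.
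\end{enumerate}
\end{conjecture}

Part (2) holds with $C_n=\frac{n-1}{n}$, by \cite{Che25} for $n=3$ and by Wang--Zhu \cite{WZ26a,WZ26b} in higher dimensions. We obtain part (1) in dimension three, including the endpoint.

\begin{corollary}\label{co:decay}
If a connected orientable 3-manifold has a complete metric of positive scalar curvature, then it has one with at most $\frac23$-quadratic decay at infinity for a suitable basepoint. Hence both parts of Conjecture \ref{conj} hold for $n=3$, with $C_3=\frac23$.
\end{corollary}

The decomposition in Theorem \ref{th:main} will be derived from a statement which only involves the curvature near infinity.

\begin{theorem}\label{th:general}
Let $M$ be a complete connected orientable Riemannian 3-manifold with $\scal>0$ outside a compact set. Then $M$ is a possibly infinite connected sum of interiors of compact irreducible 3-manifolds whose boundaries are empty or consist of tori.
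\end{theorem}

Under the hypothesis of Theorem \ref{th:previous}, the manifold is exhausted by domains bounded by spheres, and the proof reduces to the closed case. In our setting tori cannot be avoided. An exhaustion by domains bounded by tori says little by itself, as the Whitehead manifold shows. The main new step is a finiteness theorem: the complement of a compact set contains only finitely many essentially different disjoint incompressible tori going to infinity. We prove it by bounding the homology of the finite covers of closed manifolds which approximate $M$.

\medskip

The argument is organised in the following way. Section \ref{se:exhaustion} produces an exhaustion by domains bounded by spheres and tori. Section \ref{se:closed} constructs the closed approximations, and Section \ref{se:homology} bounds their hyperbolic volume and the homology of their covers. The finiteness theorem is proved in Section \ref{se:tori}. Section \ref{se:cusps} is purely topological and turns these facts into a locally finite sphere system. We deduce the decompositions in Section \ref{se:proof}. In Section \ref{se:surgery} we construct the metrics, which completes the proofs of Theorem \ref{th:main} and Corollary \ref{co:decay}.

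\medskip

\noindent\textit{Conventions.} All 3-manifolds are smooth and orientable, and $M$ is always connected and without boundary. A \emph{domain} is a compact 3-dimensional submanifold with smooth boundary. It is \emph{toral} if each boundary component is a sphere or a torus. Surfaces are embedded, and are \emph{incompressible} if each component is $\pi_1$-injective. Two incompressible tori are \emph{conjugate} in a manifold if they lie in the same component and their fundamental groups are conjugate subgroups there. We refer to \cite{Hem76,AFW15} for the Loop Theorem, the prime and JSJ decompositions, and geometrisation.

\section{Scalar curvature and exhaustion by toral domains}\label{se:exhaustion}

In this section $M$ is a complete non-compact Riemannian 3-manifold. We use Gromov's $\mu$-bubbles \cite{Gro23}, in the weighted form of Chodosh--Li.

\begin{proposition}[{\cite[Proposition 12]{CL24}}]\label{pr:bubble}
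Let $D_-\subset\intt D_+$ be connected domains such that $M-D_-$ has no relatively compact component. Let $w>0$ be smooth on $M$. Let $h$ be smooth on $B=\intt D_+-D_-$, with $h\to\pm\infty$ at $\partial D_\pm$. Let $\Omega_0\subset\intt D_+$ be a domain containing $D_-$ in its interior. Among the sets of finite perimeter which agree with $\Omega_0$ outside a compact subset of $B$, the functional
\[
\cA(\Omega)=\int_{\partial^*\Omega}w+\int_B(\mathbf 1_\Omega-\mathbf 1_{\Omega_0})\,hw
\]
is minimised by a domain.
\end{proposition}

We shall take $h=h_+-h_-$, where $h_\pm$ are the following standard barriers.

\begin{lemma}\label{le:barriers}
\leavevmode
\begin{enumerate}
\item For every domain $D_-$, there is a smooth function $h_-\geq0$ on $M-D_-$ which vanishes outside a collar of $\partial D_-$, tends to $+\infty$ at $\partial D_-$, and has $h_-^2-2|\nabla h_-|$ bounded.
\item For every compact set $K$ and every continuous function $q>0$ on $M$, there are a connected domain $D_+$ with $K\subset\intt D_+$ and a smooth function $h_+\geq0$ on $\intt D_+$ which vanishes near $K$, tends to $+\infty$ at $\partial D_+$, and satisfies $h_+^2-2|\nabla h_+|\geq-q$.
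\end{enumerate}
\end{lemma}

\begin{proof}
For (1), cut off the function $2/d(\cdot,D_-)$. For (2), we may assume $K$ connected. By completeness there is a smooth proper function $\rho\geq0$ with $|\nabla\rho|\leq1$. Take $a>\max_K\rho$, and a smooth function $\zeta\geq0$ equal to $0$ on $(-\infty,a]$ and to $1$ on $[a+1,\infty)$. For a large regular value $b$, let $D_+$ be the component of $\{\rho\leq b\}$ containing $K$, and put $h_+=2\zeta(\rho)/(b-\rho)$. Where $\rho\geq a+1$ we have $2|\nabla h_+|\leq h_+^2$. On the compact set $\{\rho\leq a+1\}$ we have $|\nabla h_+|=O(1/b)$, so the inequality holds there too when $b$ is large.
\end{proof}

The weight is provided by the next lemma, which needs no curvature assumption. Its exponents were suggested by the $L^2$ estimate of Kronheimer and Mrowka for the Thurston norm \cite{KM97}.

\begin{lemma}\label{le:weight}
There is a smooth function $v>0$ on $M$ with $\Delta v\leq v^3$ such that, for every compact set $K$ and every $\varepsilon>0$, some domain $\Omega_0$ satisfies $K\subset\intt\Omega_0$ and $\int_{\partial\Omega_0}v^2<\varepsilon$.
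\end{lemma}

\begin{proof}
Fix a smooth compactly supported function $\psi\geq0$ with $\int\psi=1$, and an increasing exhaustion by connected domains $D_j$ containing its support. The problem
\[
\Delta v_j=v_j^3-\psi\ \text{ in }D_j,\qquad v_j=0\ \text{ on }\partial D_j
\]
has a solution between the subsolution $0$ and the supersolution $(\max\psi)^{1/3}$. Extend it by zero. By the maximum principle, $v_j>0$ in $\intt D_j$ and $v_j\leq v_{j+1}$. So $v_j$ converges, smoothly on compact sets, to a bounded function $v>0$ with $\Delta v=v^3-\psi$.

For $t>0$, testing the equation against $\min(v_j,t)$ gives
\begin{equation}\label{eq:test}
\int_{\{v_j<t\}}|\nabla v_j|^2+\int v_j^3\min(v_j,t)\leq t .
\end{equation}
Dividing by $t$ and letting $t\to0$, we get $\int v_j^3\leq1$. Hence $v^3$ and $v^4$ are integrable. Choose $0<t<\min_Kv$ so small that $\int_{\{v\leq t\}}v^3<\varepsilon^2$. The sets $\{v_j<t\}$ decrease to a subset of $\{v\leq t\}$. Therefore, for $j$ large, we have $v_j>t$ on $K$ and $\int_{\{v_j<t\}}v^4<t\varepsilon^2$. The coarea formula, the Cauchy--Schwarz inequality and \eqref{eq:test} yield
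\[
\int_0^t\Big(\int_{\{v_j=s\}}v^2\Big)ds=\int_{\{v_j<t\}}v^2|\nabla v_j|<t\varepsilon .
\]
We take $\Omega_0=\{v_j\geq s\}$ for a suitable regular value $s\in(0,t)$.
\end{proof}

Exhaustions by spheres and tori also underlie \cite{CLX25,YaZ26,YoZ26}. In \cite{YoZ26} they are obtained from Green functions, for one-ended manifolds with finite first Betti number. We need them without any topological restriction.

\begin{proposition}\label{pr:exhaustion}
If $\scal\geq0$ outside a compact set, then every compact subset of $M$ lies in the interior of a connected toral domain.
\end{proposition}

\begin{proof}
Enclose the given set in a connected domain $D_-$ whose complement has no relatively compact component. Fix $h_-$ and $v$ as above. There is $\Lambda\geq0$ such that
\[
\scal+h_-^2-2|\nabla h_-|\geq-\Lambda v^2\quad\text{on }M-D_- .
\]
Put $\varepsilon=8\pi/(\Lambda+5)$. Choose $\Omega_0$ containing $D_-$ and the support of $h_-$ in its interior, with $\int_{\partial\Omega_0}v^2<\varepsilon$. Take $h_+$ from Lemma \ref{le:barriers} with $K=\Omega_0$ and $q=v^2$. Let $\Omega$ minimise $\cA$ for $w=v^2$ and $h=h_+-h_-$. Since $(\mathbf 1_\Omega-\mathbf 1_{\Omega_0})h\geq0$, we have
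\begin{equation}\label{eq:small}
\int_{\partial\Omega}v^2\leq\cA(\Omega)\leq\cA(\Omega_0)<\varepsilon .
\end{equation}

Let $\Sigma$ be a component of $\partial\Omega$, with outer normal $\nu$, mean curvature $H=\operatorname{div}_\Sigma\nu$ and Gauss curvature $\kappa$. Write $f=2\log v$. The first variation gives $H+\partial_\nu f=-h$, and the second gives
\[
\int_\Sigma\Big(|\nabla_\Sigma\varphi|^2-\big(\Ric(\nu,\nu)+|\II|^2-\nabla^2f(\nu,\nu)-\partial_\nu h\big)\varphi^2\Big)v^2\geq0
\]
for every smooth $\varphi$. Take $\varphi=1/v$, so that $v^2|\nabla_\Sigma\varphi|^2=\frac14|\nabla_\Sigma f|^2$, and substitute
\begin{align*}
\Ric(\nu,\nu)+|\II|^2&=\tfrac12\big(\scal+|\II|^2+H^2\big)-\kappa,\\
\nabla^2f(\nu,\nu)&=2v^{-1}\Delta v-\tfrac12|\nabla f|^2-\Delta_\Sigma f-H\partial_\nu f .
\end{align*}
By the Gauss--Bonnet formula,
\begin{align*}
4\pi\chi(\Sigma)&\geq\int_\Sigma\Big(\scal-4v^{-1}\Delta v+(H+\partial_\nu f)^2-2\partial_\nu h+|\II|^2+\tfrac12|\nabla_\Sigma f|^2\Big)\\
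&\geq\int_\Sigma\big(\scal-4v^2+h^2-2|\nabla h|\big)\geq-(\Lambda+5)\int_\Sigma v^2 .
\end{align*}
By \eqref{eq:small} we get $\chi(\Sigma)>-2$, so $\Sigma$ is a sphere or a torus. The component of $\Omega$ containing $D_-$ is the required domain.
\end{proof}

\section{Approximation by closed manifolds}\label{se:closed}

In Sections \ref{se:closed}--\ref{se:tori}, $(M,g)$ is a complete non-compact Riemannian 3-manifold, and $K_0$ is a compact set, possibly empty, such that $\scal>0$ on $M-\intt K_0$.

\begin{proposition}\label{pr:closed}
There are a metric $g_\infty$ on $M$, connected domains $\Omega_j\subset M$, and smooth reflection-invariant metrics $g_j$ on the doubles $Y_j=\Omega_j\cup_\partial\Omega_j$, such that:
\begin{enumerate}
\item every compact subset of $M$ lies in $\intt\Omega_j$ for $j$ large, and $g_j\to g_\infty$ smoothly on it;
\item $g_j$ has positive scalar curvature on $\Omega_j-\intt K_0$, and so does $g_\infty$ on $M-\intt K_0$.
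\end{enumerate}
\end{proposition}

The idea is that the minimising property of a $\mu$-bubble allows a conformal change which makes it mean convex. A calibration argument with a similar purpose appears in \cite{WZ26a}.

\begin{proof}
Fix a smooth function $V>0$ on $M$ with $V<\scal$ on $M-\intt K_0$. Let $D_-$ be a large connected domain containing $K_0$, whose complement has no relatively compact component. Take $h_-$ as in Lemma \ref{le:barriers}, a domain $\Omega_0$ containing $D_-$ and the support of $h_-$ in its interior, and $h_+$ for $K=\Omega_0$ and $q=V/2$. Let $\Omega$ minimise $\cA$ for $w=1$ and $h=h_+-h_-$. Its boundary has mean curvature $H=-h\geq-h_+$.

Let $\varphi$ be smooth on $\Omega$ and put $F=h_+\varphi^2$. For $t>0$ the set $\Omega-\{F>t\}$ is a competitor, and $h=h_+$ on $\{F>t\}$. So, for almost every $t>0$,
\[
\area\big(\partial\Omega\cap\{F>t\}\big)+\int_{\{F>t\}}h_+\leq\area\{F=t\}.
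\]
Integrating in $t$ gives $\int_{\partial\Omega}F+\int_\Omega h_+F\leq\int_\Omega|\nabla F|$. Since $2h_+|\varphi||\nabla\varphi|\leq\frac12h_+^2\varphi^2+2|\nabla\varphi|^2$, it follows that
\[
\int_{\partial\Omega}h_+\varphi^2\leq\int_\Omega\Big(2|\nabla\varphi|^2+\big(|\nabla h_+|-\tfrac12h_+^2\big)\varphi^2\Big)\leq\int_\Omega\Big(2|\nabla\varphi|^2+\tfrac14V\varphi^2\Big).
\]
Replace $\Omega$ by its component containing $D_-$. We obtain
\[
\int_\Omega\big(8|\nabla\varphi|^2+V\varphi^2\big)+2\int_{\partial\Omega}H\varphi^2\geq\int_\Omega\big(4|\nabla\varphi|^2+\tfrac12V\varphi^2\big).
\]
By the trace theorem, the quadratic form on the left stays positive definite when $H$ is replaced by $H-\delta$ for a small $\delta>0$. The first eigenfunction $u>0$ of this modified form satisfies
\[
-8\Delta u+Vu=\lambda u\ \text{ in }\Omega,\qquad4\partial_\nu u+Hu=\delta u\ \text{ on }\partial\Omega,
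\]
with $\lambda>0$. The metric $u^4g$ has scalar curvature $u^{-4}(\scal-V+\lambda)$, and the boundary has mean curvature $\delta u^{-2}>0$ for it.

Let $D_-$ run through an exhaustion. This gives $\Omega_j,u_j,\lambda_j$, and we normalise $u_j$ to equal $1$ at a fixed point. A test function supported in a fixed ball shows that $\lambda_j$ is bounded. By the Harnack inequality and Schauder estimates, a subsequence satisfies $\lambda_j\to\lambda_\infty\geq0$ and $u_j\to u_\infty>0$ smoothly on compact sets. The metrics $u_j^4g$ and $g_\infty=u_\infty^4g$ have positive scalar curvature outside $\intt K_0$.

It remains to smooth the doubles, as in \cite[Theorem 5.7]{GL80a}. We use the local statement \cite[Theorem 5]{BMN11}: if two metrics agree along the boundary and the first has strictly larger mean curvature, then the first can be changed in an arbitrarily thin collar so as to equal the second near the boundary, with scalar curvature at least the minimum of the two up to an arbitrarily small error. Apply it to $u_j^4g$ and to a metric of the form $dt^2+(1-Lt^2)g_\partial$ near $\partial\Omega_j$, where $t$ is the distance to the boundary and $g_\partial$ the induced metric. For $L$ large, the latter has positive scalar curvature near $t=0$, and it doubles smoothly. This defines $g_j$.
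\end{proof}

We write $\pi_j:Y_j\to\Omega_j\subset M$ for the folding map. It is the identity on the first copy of $\Omega_j$. Hence a submanifold of $\Omega_j$ which is $\pi_1$-injective in $M$ is also $\pi_1$-injective in $Y_j$.

\section{Scalar curvature and homology of finite covers}\label{se:homology}

For a closed 3-manifold $Y$, let $\hvol(Y)$ be the total volume of the hyperbolic pieces in the geometric decompositions of its prime summands. Let $b(Y)$ be the dimension of the quotient of $H_2(Y;\R)$ by the span of the classes of embedded spheres.

\begin{proposition}\label{pr:bounds}
There is a constant $C_0$ such that, for all large $j$:
\begin{enumerate}
\item $\hvol(Y_j)\leq C_0$;
\item every $d$-sheeted cover $\tilde Y$ of $Y_j$, connected or not, satisfies $b(\tilde Y)\leq C_0\,d$.
\end{enumerate}
\end{proposition}

We rely on three known results about a closed connected Riemannian 3-manifold $Y$.
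\begin{itemize}
\item If $\scal\geq-6$, then $\vol(Y)\geq\hvol(Y)$. This is due to Perelman \cite{Per03}; see \cite[Section 3]{AST07}.
\item If $u:Y\to\R/\Z$ is harmonic and non-constant, then $\int_Y\scal|du|\leq4\pi\int_{\R/\Z}\chi(u^{-1}(\theta))\,d\theta$. This is due to Stern \cite[Theorem 1.1]{Ste22}.
\item The zero set of a nonzero harmonic 1-form has Hausdorff dimension at most one \cite{Bar97}.
\end{itemize}

Stern's inequality loses its strength when the fibres contain spheres, and $Y_j$ may contain many non-separating spheres. To deal with this, let $\cH(Y)$ be the space of harmonic 1-forms $\beta$ such that $\int_S*\beta=0$ for every embedded sphere $S$. By Hodge theory, $\dim\cH(Y)=b(Y)$.

\begin{lemma}\label{le:stern}
Every $\beta\in\cH(Y)$ satisfies $\int_Y\scal|\beta|\leq0$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is connected and $\beta\neq0$. Represent a basis of $H_1(Y;\R)$ by embedded loops, perturbed off the zero set of $\beta$. Their Thom forms $\eta_1,\dots,\eta_m$ represent a basis of $H^2(Y;\R)$, and can be taken with support in $\{|\beta|\geq2c\}$ for some $c>0$.

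Let $\beta_n\to\beta$ be harmonic forms with rational periods. For $n$ large, $|\beta_n|\geq c$ on the supports of the $\eta_a$. Write $[*(\beta_n-\beta)]=\sum_a\varepsilon_{n,a}[\eta_a]$, so that $\varepsilon_{n,a}\to0$. A positive multiple of $\beta_n$ is the differential of a harmonic map $u_n:Y\to\R/\Z$. Suppose that a component $S$ of a regular fibre of $u_n$ is a sphere, and orient it by $\beta_n$. Then
\[
0<\int_S|\beta_n|=\int_S*(\beta_n-\beta)=\sum_a\varepsilon_{n,a}\int_S\eta_a\leq\Big(c^{-1}\sum_a|\varepsilon_{n,a}|\sup|\eta_a|\Big)\int_S|\beta_n| .
\]
The factor in brackets does not depend on $S$ and tends to zero. So, for $n$ large, no regular fibre of $u_n$ contains a sphere, and Stern's inequality gives $\int_Y\scal|\beta_n|\leq0$. Now let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:bounds}]
(1) The negative part $\scal^-$ of the scalar curvature of $g_j$ is supported in the two copies of $K_0$. Hence $\|\scal^-\|_{3/2}$ is bounded independently of $j$. If $g_j$ is conformal to a metric with $\scal\geq0$, then scaling that metric down shows that $\hvol(Y_j)=0$. Otherwise, by the solution of the Yamabe problem, some metric $u^4g_j$ has scalar curvature $-6$. Then
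\[
6\int u^6=-\int\big(8|\nabla u|^2+\scal u^2\big)\leq\|\scal^-\|_{3/2}\Big(\int u^6\Big)^{1/3}.
\]
This bounds the volume $\int u^6$ of $u^4g_j$, and hence $\hvol(Y_j)$.

(2) We use a dimension count in the spirit of Li--Tam \cite{LT92}. Fix a compact neighbourhood $K_1$ of $K_0$, and let $\tilde K_i\subset\tilde Y$ be the preimage of $\pi_j^{-1}(K_i)$. Give $\tilde Y$ the lifted metric. Since $g_j\to g_\infty$ on $K_1$, all the constants below can be chosen independently of the large index $j$ and of the cover.

The scalar curvature is positive outside $\tilde K_0$. It has a uniform positive lower bound on $\tilde K_1-\tilde K_0$ and a uniform lower bound on $\tilde K_0$. So Lemma \ref{le:stern} gives
\begin{equation}\label{eq:doubling}
\int_{\tilde K_1}|\beta|\leq c_1\int_{\tilde K_0}|\beta|\qquad\text{for all }\beta\in\cH(\tilde Y).
\end{equation}
It also shows that such a form vanishes identically if it vanishes on $\tilde K_0$.

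Choose $r_0>0$ such that the $g_j$-balls of radius $2r_0$ centred on $K_0$ are embedded and lie in $K_1$. For $r<r_0/2$, choose a finite set $P\subset K_0$ which is $r$-dense in $K_0$ for all these metrics. Its preimage $\tilde P\subset\tilde K_0$ has $2d|P|$ points. If $\beta\in\cH(\tilde Y)$ vanishes on $\tilde P$, then interior elliptic estimates give
\[
|\beta(y)|\leq r\sup_{B(y,r_0/2)}|\nabla\beta|\leq c_2\,r\int_{B(y,r_0)}|\beta|\qquad\text{for }y\in\tilde K_0 .
\]
Integrating in $y$ and using \eqref{eq:doubling}, we obtain
\[
\int_{\tilde K_0}|\beta|\leq c_3\,r\int_{\tilde K_1}|\beta|\leq c_1c_3\,r\int_{\tilde K_0}|\beta|,
\]
with $c_3$ independent of $r$. Fix $r$ with $c_1c_3r<1$. Then $\beta=0$. Thus evaluation on $\tilde P$ is injective on $\cH(\tilde Y)$, and $b(\tilde Y)\leq6|P|\,d$.
\end{proof}

\section{Scalar curvature and incompressible tori}\label{se:tori}

The purpose of this section is to prove the following finiteness theorem.

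\begin{theorem}\label{th:tori}
Let $M$ be a complete non-compact Riemannian 3-manifold with $\scal>0$ outside a compact set. There is an upper bound on the number of disjoint, pairwise non-conjugate incompressible tori in $M$.
\end{theorem}

For a compact 3-manifold $Z$, let $\hat Z$ be obtained by capping off its boundary spheres. By Kneser's theorem, surgery along some finite sphere system turns $\hat Z$ into a union of irreducible manifolds. Moreover, gluing irreducible manifolds along incompressible tori gives an irreducible manifold. Applying Kneser's theorem to the pieces, we see that the system can be chosen to miss any given finite family of disjoint incompressible tori. We call this a \emph{reduction of $Z$ away from these tori}.

A \emph{hyperbolic block} of $M$ is a connected domain $Q\subset M$, whose boundary is incompressible in $M$ and contains a torus, such that $\intt\hat Q$ has a complete hyperbolic metric of finite volume.

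\begin{lemma}\label{le:blocks}
As $Q$ ranges over the hyperbolic blocks of $M$, the manifolds $\hat Q$ fall into finitely many diffeomorphism types.
\end{lemma}

\begin{proof}
Let $Q_1,\dots,Q_k$ be blocks of distinct types, not necessarily disjoint. For $j$ large they lie in $\intt\Omega_j$, and their boundaries are incompressible in $Y_j$. Fix $i$. Perform surgery on $Y_j$ along the spheres of $\partial Q_i$, and reduce the complement of $\hat Q_i$. The result is a union of closed irreducible manifolds. By uniqueness of the prime decomposition, those which are not 3-spheres are prime summands of $Y_j$. One of them contains $\hat Q_i$ with incompressible boundary, so $\hat Q_i$ is one of its hyperbolic pieces, by uniqueness of the JSJ decomposition.

Thus $Y_j$ has at least $k$ distinct hyperbolic pieces. Volumes of hyperbolic 3-manifolds have a positive lower bound, so Proposition \ref{pr:bounds}(1) bounds $k$.
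\end{proof}

We next construct covers by the method of Hempel \cite{Hem87}. Let $p$ be a prime, and let $W$ be a compact connected 3-manifold with non-empty incompressible boundary made of tori. A \emph{$p$-cover} of $W$ is a connected finite regular cover in which every boundary torus corresponds to the subgroup $p\Z^2\subset\Z^2$ of the torus below it. We call it \emph{large} if each component of $\partial W$ has at least three preimages. The product $\T^2\times I$ has a $p$-cover, and so does the orientable $I$-bundle $\KI$ over the Klein bottle. In both cases we take the cover defined by the subgroup $p\Z^2$ of a boundary torus, whose total space is $\T^2\times I$.

\begin{lemma}\label{le:covers}
If $W$ is hyperbolic, it has a large $p$-cover for all but finitely many $p$. If $W$ is Seifert fibred and is neither $\T^2\times I$ nor $\KI$, it has a large $p$-cover for every $p\geq7$.
\end{lemma}

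\begin{proof}
In the hyperbolic case, rigidity allows us to assume that $\pi_1(W)\subset\mathrm{SL}_2(\mathcal O)/\{\pm\mathrm{Id}\}$, where $\mathcal O$ is the ring of integers of a number field with one integer $m$ inverted. The elements of a peripheral subgroup have the form $\pm(\mathrm{Id}+N(\gamma))$. Here $N$ is an additive injection of $\Z^2$ into the traceless matrices, which form a free $\Z[1/m]$-module of finite rank. For all but finitely many $p$, the reduction of $N$ modulo $p$ is injective on $(\Z/p)^2$. The kernel of reduction modulo $p$ on $\pi_1(W)$ then defines a $p$-cover. Since $\pi_1(W)$ is not solvable, its second derived subgroup contains a nontrivial element, and this element survives for $p$ large. The deck group then has no abelian subgroup of index at most two, so the cover is large.

In the Seifert case, the base orbifold $B$ has $\chi(B)<0$. If it has $s$ boundary circles, then $\chi(B)\leq-s/6$. Attaching to each of them a disc with a cone point of order $p\geq7$ therefore gives a closed hyperbolic orbifold. This orbifold is finitely covered by a closed orientable surface $\Sigma$. The induced cover $W'$ of $W$ is a circle bundle over $\Sigma$ minus some discs. Each of its boundary tori has group $\langle c^p,f\rangle$, where $f$ is the fibre and $(c,f)$ is a basis for the torus below. Filling $W'$ along the curves $c^p$ gives a circle bundle over $\Sigma$. After replacing $\Sigma$ by a connected $p$-sheeted cover, its Euler number is divisible by $p$. There is then a homomorphism $\pi_1(W')\to\Z/p$ which is nonzero on $f$ and kills every $c^p$. Its kernel meets each peripheral subgroup of $\pi_1(W)$ exactly in $p\Z^2$, and so does the normal core of this kernel. The core defines a $p$-cover of degree at least $p^3$, which is therefore large.
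\end{proof}

\begin{lemma}\label{le:count}
Let $A$ be a compact connected irreducible 3-manifold whose boundary is empty or made of incompressible tori. Let $T_1,\dots,T_n\subset\intt A$, with $n\geq1$, be disjoint, pairwise non-conjugate incompressible tori. Cut $A$ along them, and suppose that each hyperbolic JSJ piece of the result has a large $p$-cover, where $p\geq7$. Then $A$ has a finite cover $\tilde A$, of some degree $d$, in which the tori lying over the $T_k$ span a subspace of $H_2(\tilde A;\R)$ of dimension at least $nd/(6p^2)$.
\end{lemma}

\begin{proof}
Suppose first that some $T_k$ has the same complementary piece $\T^2\times I$ on both sides, or a piece $\KI$ on each side. Then $n=1$, and $A$ or a double cover of $A$ is a torus bundle whose fibre lies over $T_1$. This proves the lemma in these cases, which we now exclude.

By geometrisation, each JSJ piece of the cut manifold is hyperbolic or Seifert fibred. Choose a $p$-cover of each piece, large unless the piece is $\T^2\times I$ or $\KI$. By taking disjoint copies, arrange that all these covers have the same degree $d$. Over each side of each cutting torus lie $d/p^2$ copies of the same cover of that torus. So the covers can be glued into a cover $\tilde A\to A$.

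The preimage $\tilde T$ of $\bigcup T_k$ has $e=nd/p^2$ components. Call a component of $\tilde A$ cut along $\tilde T$ a \emph{closed region} if it misses $\partial\tilde A$. The number $z$ of closed regions is $\dim H_3(\tilde A,\tilde T;\R)$. By the exact sequence of the pair, the components of $\tilde T$ span a subspace of dimension at least $e-z$.

Let each closed region distribute a unit mass equally among its boundary tori. Consider one side of a component of $\tilde T$, and let $V$ be the piece of $A$ cut along the $T_k$ which lies below it.
\begin{itemize}
\item If $V=\T^2\times I$, then its other boundary torus lies in $\partial A$, because the $T_k$ are pairwise non-conjugate. This side receives nothing.
\item If $V=\KI$, this side receives $\frac12$.
\item Otherwise the JSJ piece of $V$ adjacent to this side is neither $\T^2\times I$ nor $\KI$. Its cover is large, so this side receives at most $\frac13$.
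\end{itemize}
No torus has two sides of the second kind. Hence $z\leq\frac56e$, and $e-z\geq e/6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tori}]
By Lemmas \ref{le:blocks} and \ref{le:covers}, we can fix a prime $p\geq7$ such that $\hat Q$ has a large $p$-cover for every hyperbolic block $Q$ of $M$. Let $T_1,\dots,T_n$ be disjoint, pairwise non-conjugate incompressible tori. We show that $n\leq6p^2C_0$.

Take $j$ so large that Proposition \ref{pr:bounds} applies and the tori lie in $\intt\Omega_j$. By Proposition \ref{pr:exhaustion}, there is a connected toral domain $Z\supset\Omega_j$. We first compress its boundary while keeping track of 1-handles, a device from the theory of end reductions \cite{BT87}. We claim that there is a toral domain $Z'$, with boundary incompressible in $M$ and with the $T_k$ in its interior, such that $Z$ lies in a connected manifold $Z''\subset M$ obtained by attaching disjoint 1-handles to $Z'$.

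Start with $Z'=Z''=Z$. If $\partial Z'$ is compressible, the Loop Theorem applied to $\partial Z'\cup\bigcup T_k$ gives a compressing disc $D$ whose interior misses this surface. Its boundary lies on a torus of $\partial Z'$, and we move it off the feet of the handles. If $D\subset Z'$, remove a thin neighbourhood of $D$ from $Z'$ and regard it as a new 1-handle. If $D$ lies outside $Z'$, isotope it so that it meets the handles in cocore discs, and add a thin neighbourhood of $D$ to both $Z'$ and $Z''$. This only subdivides the handles. Each step turns a torus of $\partial Z'$ into a sphere, so the process stops and the claim follows.

The components of $Z'$ are $\pi_1$-injective in $M$. Reduce $Z'$ away from the $T_k$, and let $A_1,\dots,A_m$ be the resulting components which contain some $T_k$. By van Kampen's theorem, $\pi_1(A_1)*\dots*\pi_1(A_m)$ is a free factor of $\pi_1(Z'')$. Each $A_i$ is irreducible with infinite fundamental group, so the wedge $A^*=A_1\vee\dots\vee A_m$ is aspherical. The projection onto the free factor is therefore induced by a map $Z''\to A^*$. Composing with $\pi_j$, we get a map
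\[
\Phi:Y_j\to A^*
\]
whose restriction to each $T_k$ is homotopic to the inclusion of $T_k$ in $A^*$.

The group $\pi_1(A_i)$ injects into $\pi_1(M)$. Hence each hyperbolic JSJ piece of $A_i$ cut along the $T_k$ gives a hyperbolic block of $M$, once its boundary is pushed off the caps and the caps are removed. So Lemma \ref{le:count} applies to every $A_i$ with our fixed prime $p$. By taking disjoint copies, we may assume that the covers $\tilde A_i$ have a common degree $d$. Identifying their fibres over the wedge point gives a $d$-sheeted cover $\tilde A^*$ of $A^*$, with $H_2(\tilde A^*;\R)=\bigoplus_iH_2(\tilde A_i;\R)$.

Let $\tilde Y\to Y_j$ be the pull-back of this cover by $\Phi$. The induced map $H_2(\tilde Y;\R)\to H_2(\tilde A^*;\R)$ kills all spheres, since $A^*$ is aspherical. Its image contains the class of every torus lying over some $T_k$. Therefore
\[
\frac{nd}{6p^2}\leq b(\tilde Y)\leq C_0\,d.\qedhere
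\]
\end{proof}

\section{Sphere systems and cusps}\label{se:cusps}

No metric is involved in this section. Let $X$ be a 3-manifold without boundary, possibly disconnected. We consider two properties.
\begin{itemize}
\item[(E)] Every compact subset of $X$ lies in the interior of a toral domain.
\item[(F)] For every compact set $K$, any family of disjoint tori which is locally finite in $X$ and incompressible in $X-K$ falls into finitely many conjugacy classes in $X-K$.
\end{itemize}
Say that a connected 3-manifold has \emph{finite type} if it is the interior of a compact manifold whose boundary is empty or made of tori.

\begin{theorem}\label{th:topology}
If $X$ satisfies \textup{(E)} and \textup{(F)}, then there is a sphere system $\cS$ such that every component of $X_\cS$ has finite type.
\end{theorem}

The difficulty is to keep the system locally finite. The caps form a locally finite family of disjoint balls, so a locally finite family of surfaces in $X_\cS$ can be pushed off them by an isotopy supported near them. In particular, two successive surgeries amount to a single one.

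\begin{lemma}\label{le:inherit}
Let $\cS$ be a sphere system in $X$.
\begin{enumerate}
\item A torus disjoint from $\cS$ is incompressible in $X$ if and only if it is so in $X_\cS$. Two such incompressible tori are conjugate in $X$ if and only if they are so in $X_\cS$.
\item Each of the properties \textup{(E)} and \textup{(F)} passes from $X$ to $X_\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume $X$ connected. The group $\pi_1(X)$ acts on the tree dual to the lift of $\cS$ to the universal cover. The edge stabilisers are trivial, and the vertex stabilisers are the conjugates of the fundamental groups of the components of $X_\cS$. These groups therefore inject into $\pi_1(X)$. A nontrivial subgroup fixes at most one vertex, which gives the statement on conjugacy.

(2) Call a compact set $K\subset X$ \emph{saturated} if each sphere of $\cS$ either lies in $\intt K$ or misses $K$. It then determines a compact set $K_\cS\subset X_\cS$, whose complement is obtained from $X-K$ by surgery. By local finiteness, every compact subset of $X_\cS$ lies in some $K_\cS$.

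Assume (E), and take a toral domain $Z$ with $K\subset\intt Z$ and $\partial Z$ transverse to $\cS$. The spheres meeting $\partial Z$ miss $K$. Remove the circles of intersection one at a time, by adding to $Z$ or deleting from it a thin neighbourhood of an innermost disc on a sphere. This never increases the genus of a boundary component. We obtain a toral domain with boundary disjoint from $\cS$, hence a toral domain of $X_\cS$ containing $K_\cS$ in its interior.

Suppose that (F) fails in $X_\cS$. It then fails for some $K_\cS$, since enlarging the compact set only discards finitely many tori. Push the tori off the caps. By (1) applied to $X-K$, they violate (F) in $X$.
\end{proof}

A \emph{punctured product} between two tori $T$ and $T'$ is a domain $Q$, bounded by $T$, $T'$ and some spheres, such that $\hat Q\cong\T^2\times I$.

\begin{lemma}\label{le:product}
Let $\mathcal T$ be a finite family of disjoint incompressible tori in a 3-manifold $U$ without boundary. If two of them are conjugate, then $U$ contains a punctured product between them whose boundary spheres miss $\mathcal T$.
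\end{lemma}

\begin{proof}
The two tori are conjugate in some domain containing $\mathcal T$ in its interior. Reduce this domain away from $\mathcal T$. By Lemma \ref{le:inherit}(1), the two tori are conjugate in an irreducible component. This component is aspherical, so they are homotopic. By Waldhausen's theorem \cite[Proposition 5.4]{Wal68}, disjoint homotopic incompressible tori in an irreducible manifold cobound a product. Remove from this product slight enlargements of the caps it contains.
\end{proof}

A \emph{cusp} is a properly embedded copy of $\T^2\times[0,\infty)$. A sphere in $\T^2\times(t,\infty)$ bounds a ball there. So the balls bounded by a sphere system inside a cusp form a locally finite family, and surgery replaces the outermost ones by caps. Thus a torus which bounds a cusp still does so after any surgery disjoint from this torus.

Given a compact set $K$, we say that a torus $T$ \emph{escapes from $K$} if it is incompressible in $X-K$ and is conjugate in $X-K$ to tori lying outside any prescribed compact subset of $X$.

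This property also survives surgery along a system $\cS$ disjoint from $K\cup T$. Indeed, a torus $T'$ which is far enough away meets only spheres that are far away. If $T'$ is incompressible in $X-K$ and transverse to $\cS$, each circle of $T'\cap\cS$ bounds a disc in $T'$. Exchanging such discs for innermost discs on the spheres moves $T'$ off $\cS$ without changing its fundamental group. Lemma \ref{le:inherit}(1) then applies.

\begin{lemma}\label{le:cusp}
Suppose that $X$ satisfies \textup{(F)}. Let $K$ be compact, let $\mathcal T$ be a finite family of disjoint incompressible tori in $X-K$, and suppose that $T\in\mathcal T$ escapes from $K$. Then there is a sphere system $\cS$, disjoint from $K$ and $\mathcal T$, such that $T$ bounds a cusp of $X_\cS$ disjoint from $K$.
\end{lemma}

\begin{proof}
Take a compact exhaustion $C_1\subset C_2\subset\cdots$ of $X$, with $K$ and $\mathcal T$ contained in $C_1$. Take a sequence of disjoint tori which are conjugate to $T$ in $X-K$ and leave every compact set. By (F) and a diagonal argument, we may assume that for every compact set $C\supset K$, all but finitely many of them are pairwise conjugate in $X-C$.

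We choose a subsequence $T_i$ and punctured products $Q_i$ between $T_i$ and $T_{i+1}$ by induction. Put
\[
E_i=C_i\cup T_1\cup\dots\cup T_{i-1}\cup Q_1\cup\dots\cup Q_{i-2}.
\]
Choose $T_i$ so late in the sequence that it and all later tori lie in $X-E_i$ and are conjugate there. If $i\geq2$, use Lemma \ref{le:product} to choose $Q_{i-1}\subset X-E_{i-1}$. The family $(Q_i)$ is locally finite and misses $C_1$. Moreover, $Q_i\cap Q_l=\emptyset$ when $|i-l|\geq2$, and $Q_i$ meets no $T_l$ other than $T_i$ and $T_{i+1}$.

The boundary spheres of consecutive products may cross. We leave the odd products unchanged and modify the even ones, which are pairwise disjoint. Make the spheres transverse. On a boundary sphere of an odd product, take a disc $D$ which is innermost for the circles of intersection with all the even boundaries. Then $\partial D$ lies on a boundary sphere of some even $Q_i$. There are two cases.
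\begin{itemize}
\item If $D$ lies outside $Q_i$, add a thin neighbourhood of $D$ to $Q_i$. This creates one more puncture.
\item If $D\subset Q_i$, then $D$ cuts a punctured ball off $Q_i$, because $\T^2\times I$ is irreducible. Discard it together with a thin neighbourhood of $D$.
\end{itemize}
In both cases the even $Q_i$ remain disjoint punctured products between the same tori, and the number of circles drops. Each odd sphere requires finitely many steps, and material is only added in a small neighbourhood of it. In the end the family $(Q_i)$ is still locally finite and misses $C_1$, each $Q_i$ still meets no other $T_l$, and the boundary spheres of all the $Q_i$ form a sphere system $\cS'$.

In $X_{\cS'}$ the tori $T_i$ and $T_{i+1}$ cobound a product $\Pi_i\cong\T^2\times I$, since any sphere of $\cS'$ in the interior of $Q_i$ only splits off a 3-sphere. Each $\Pi_i$ is the closure of a component of $X_{\cS'}-\bigcup_lT_l$. These components are distinct and form a locally finite family. Hence $\bigcup_i\Pi_i$ is a cusp bounded by $T_1$ and disjoint from $C_1$.

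Finally, $T$ and $T_1$ are conjugate in $X_{\cS'}-K$. Lemma \ref{le:product} gives a punctured product between them in this manifold, whose spheres miss $\mathcal T$. It lies outside the cusp, because $T$ does. Surgery along its spheres extends the cusp up to $T$.
\end{proof}

\begin{proposition}\label{pr:local}
Suppose that $X$ satisfies \textup{(E)} and \textup{(F)}, and let $K$ be compact, connected and non-empty. There is a sphere system $\cS$ disjoint from $K$ such that the component of $X_\cS$ containing $K$ has finite type.
\end{proposition}

\begin{proof}
Take an exhaustion by toral domains $Z_l\subset\intt Z_{l+1}$ with $K\subset\intt Z_1$. By (F), the tori of $\bigcup_l\partial Z_l$ which are incompressible in $X-K$ fall into finitely many conjugacy classes. For $l$ large, those lying in $\partial Z_l$ all belong to infinite classes, and so escape from $K$.

Fix such an $l$, and compress $\partial Z_l$ in $X-K$ as long as possible by the Loop Theorem. Each compression turns one torus into a sphere, leaves the other tori unchanged, and keeps $K$ inside the domain. Then perform surgery along the boundary spheres. Now $K$ lies in the interior of a domain $Z$ whose boundary is a finite family $\mathcal T$ of tori escaping from $K$.

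Apply Lemma \ref{le:cusp} to the members of $\mathcal T$ one after another. This is legitimate, since property (F), escaping from $K$ and bounding a cusp all survive the surgeries. Let $Z^0$ be the component containing $K$ of the domain obtained from $Z$ by these surgeries. Each torus of $\partial Z^0$ bounds a cusp which misses $K$, and hence misses the connected set $\intt Z^0$. So the component of $K$ in the final manifold is $Z^0$ with a cusp attached to each boundary torus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:topology}]
Let $\emptyset=C_0\subset C_1\subset\cdots$ be a compact exhaustion of $X$. We construct sphere systems $\emptyset=\cS_0\subset\cS_1\subset\cdots$ such that:
\begin{enumerate}
\item every component of $X_{\cS_i}$ which meets $C_i$ has finite type;
\item the spheres of $\cS_{i+1}-\cS_i$ miss $C_{i+1}$ and lie in none of these components.
\end{enumerate}
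Here $C_i$ also denotes the compact subset of the cut manifold lying over it.

Suppose that $\cS_i$ is given. Finitely many components of $X_{\cS_i}$ meet $C_{i+1}$ but not $C_i$, and they satisfy (E) and (F) by Lemma \ref{le:inherit}. In each of them, choose a compact connected set $K$ which contains its part of $C_{i+1}$ and contains every cap it meets. Apply Proposition \ref{pr:local}, push the new spheres off the remaining caps, and add them to $\cS_i$. This defines $\cS_{i+1}$.

By (2), the union $\cS=\bigcup_i\cS_i$ is locally finite. A component of $X_\cS$ meets some $C_i$. By (2) it is then a component of $X_{\cS_i}$, and by (1) it has finite type.
\end{proof}

\section{Proof of the decomposition theorem}\label{se:proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
If $M$ is closed, this is Kneser's theorem. Suppose that $M$ is non-compact. It satisfies (E) by Proposition \ref{pr:exhaustion}.

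Suppose that (F) fails for some compact set $K$. Then there is an infinite locally finite family of disjoint tori which are incompressible and pairwise non-conjugate in $X-K$, where $X=M$. Let $D$ be a non-empty domain with $K\subset\intt D$. Infinitely many of the tori lie in the interior of the same component $N$ of $M-\intt D$. The double of $N$ retracts onto $N$, so these tori are incompressible and pairwise non-conjugate in the double. But the doubled metric, smoothed in any way near the compact surface $\partial N$, is complete and has positive scalar curvature outside a compact set. This contradicts Theorem \ref{th:tori}.

By Theorem \ref{th:topology}, there is a sphere system $\cS$ such that every component of $M_\cS$ has finite type. Reduce each of them along finitely many further spheres. A compact subset of $M$ meets only finitely many components, so the enlarged system is still locally finite.
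\end{proof}

\begin{proof}[Proof of the direct implication in Theorem \ref{th:main}]
The closed case being known, let $M$ be complete and non-compact with $\scal>0$. Apply Proposition \ref{pr:closed} with $K_0=\emptyset$. The closed manifolds $Y_j$ have positive scalar curvature. So $\pi_1(Y_j)$ is a free product of finitely many finite or infinite cyclic groups, and is virtually free.

Let $W$ be a compact irreducible manifold whose interior is a summand given by Theorem \ref{th:general}. Shrink $W$ into its interior, push its boundary off the caps, and remove slight enlargements of the caps it contains. This gives a $\pi_1$-injective domain of $M$ with fundamental group $\pi_1(W)$. It lies in $\Omega_j$ for $j$ large. Hence $\pi_1(W)$ embeds in $\pi_1(Y_j)$ and is virtually free.

If $\partial W\neq\emptyset$, then its tori are compressible, since $\pi_1(W)$ does not contain $\Z^2$. An irreducible manifold with a compressible boundary torus is a solid torus, so $\intt W\cong\R^2\times\Sp^1$.

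If $W$ were closed with infinite fundamental group, it would be aspherical. A finite cover with free fundamental group would then have vanishing third homology, which is absurd. So if $W$ is closed, $\pi_1(W)$ is finite, and $W$ is spherical by Perelman's theorem.
\end{proof}

\section{Metrics with critical decay on infinite connected sums}\label{se:surgery}

The next result gives the converse implication in Theorem \ref{th:main}. Combined with the direct implication and with \cite{Che25}, it also gives Corollary \ref{co:decay}.

\begin{theorem}\label{th:surgery}
Let $M$ be a possibly infinite connected sum of spherical manifolds and copies of $\Sp^2\times\Sp^1$ and $\R^2\times\Sp^1$. Then $M$ has a complete metric of positive scalar curvature with at most $\frac23$-quadratic decay at infinity for some basepoint.
\end{theorem}

We use two known constructions. First, by \cite[Section 2]{Che25} with exponent $\frac13$, the manifold $\R^2\times\Sp^1$ has a complete metric of positive scalar curvature which is of the form $dr^2+r^{2/3}g_{\mathrm{flat}}$ on an end $[r_1,\infty)\times\T^2$. On this end $\scal=\frac23r^{-2}$.

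The second is the neck of Gromov and Lawson \cite{GL80b}, which was applied to infinite sums of closed manifolds in \cite[Section 9]{BGS24}. Suppose that $\scal>s>0$ on a neighbourhood $U$ of a point $y$ in a Riemannian 3-manifold. Then, for every sufficiently small $\delta>0$, the metric can be changed on a punctured ball around $y$ inside $U$ so that it still has $\scal>s$ there and is isometric to $\Sp^2(\delta)\times[0,\infty)$ near the puncture.

\begin{proof}
Let $\cS$ be a sphere system giving the decomposition. After adding a small trivial sphere, we may list the components of $M_\cS$ as $N_0=\Sp^3,N_1,N_2,\dots$, where $N_0$ has a single cap. Give each closed summand a metric of positive scalar curvature, and each open summand the metric above.

For $k\geq1$, define a function $\rho_0$ on $N_k$ as follows. If $N_k$ is closed, it is a constant $a_k$. If $N_k$ is open, it equals $a_k+r$ on the end and $a_k+r_1$ elsewhere. Choose $a_k\geq k+1$ so large that $\scal>\frac23(\rho_0-1)^{-2}$ on all of $N_k$. Then $\rho_0$ is locally 1-Lipschitz, and it is proper on $\bigsqcup_{k\geq1}N_k$.

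The centres of the caps form a closed discrete set, so the values of $\rho_0$ at these centres form a closed discrete subset of $[2,\infty)$. Choose a nondecreasing 1-Lipschitz function $\eta$ with $t-1\leq\eta(t)\leq t$ which is constant near each of these values. Put $\rho=\eta\circ\rho_0$ on $N_k$ for $k\geq1$, and $\rho=0$ on $N_0$. Then $\rho$ is proper, locally 1-Lipschitz and constant near each centre. Outside $N_0$ we have $\rho\geq1$ and
\begin{equation}\label{eq:decay}
\scal>\tfrac23\,\rho^{-2}.
\end{equation}

Each sphere of $\cS$ corresponds to two centres $y$ and $y'$. Insert Gromov--Lawson necks of a common radius $\delta\leq1$ at these points, within disjoint neighbourhoods on which $\rho$ is constant. We can do so preserving \eqref{eq:decay} outside $N_0$, and preserving $\scal>0$ on $N_0$. Truncate the two necks and join them, compatibly with the orientations, by a cylinder $\Sp^2(\delta)\times[0,\ell]$ with $\ell\geq|\rho(y)-\rho(y')|$. Extend $\rho$ affinely along this cylinder.

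The resulting manifold is diffeomorphic to $M$ and has positive scalar curvature. On it $\rho$ is proper and 1-Lipschitz, so the metric is complete. The cylinders have $\scal\geq2$. Hence \eqref{eq:decay} holds outside the compact set formed by $N_0$ and the cylinder attached to it. Finally, for a basepoint $x$ in $N_0$ we have $\rho\leq d(x,\cdot)$. Therefore $\scal>\frac23\,d(x,\cdot)^{-2}$ outside this compact set.
\end{proof}

\end{document}
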